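\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newcommand{\cM}{{\cal M}}
\newcommand{\Cin}{\underline{C}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Hess}{\operatorname{Hess}}
\begin{document}

\begin{center}
{\Large\bf ${\bf N=2}$ EXTREMAL BLACK HOLES\\[2mm] AS DYNAMICAL ATTRACTORS}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vskip 1cm
\centerline{\bf ABSTRACT}
\begin{quotation}
The extremal black holes of N = 2 supergravity with vector multiplets are proved to be nonlinearly stable under time-dependent spherically symmetric perturbations, for any prepotential, charges and asymptotic moduli which admit a regular attractor flow. If the data lie within $\ep$ of the BPS bound, the horizon radius stays within $O(\ep^{1/2})$ and the horizon moduli within $O(\ep^{1/4})$ of their attractor values for all time. The exterior settles down to a single static black hole, which is the supersymmetric soliton exactly when the final Bondi mass equals the central charge. The proof rests on a Bogomolny identity valid on every light cone of an evolving solution. When the central charge is positive and proper on moduli space, relaxation to the set of static black holes follows for data of any size.
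\end{quotation}
\newpage

\section{Introduction}

Supersymmetric solitons are expected to be stable, but for black holes this expectation is hard to justify. Ferrara, Kallosh and Strominger \cite{FKS} found that the extremal black holes of N = 2 supergravity are solitons along which the moduli run to a fixed point set by the charges. This attractor mechanism has since been extended to general charges, several centres and non-supersymmetric holes \cite{S,FGK,BLS}. These solutions are stationary, and the attraction takes place in the radial direction. The BPS bound \cite{GH} does not by itself give attraction in time, because the energy barely sees the horizon, where derivatives of perturbations are known to grow \cite{Ar}. The strongest nonlinear results we know are those of Angelopoulos, Kehle and Unger \cite{AKU}. They carried the spherical stability theory of the Reissner-Nordstr\"om solution \cite{DR} up to extremality, with decay rates and a description of the black hole threshold. Their scalar is small and does not couple to the gauge field, so there is neither scalar hair nor an attractor. For coupled moduli there are numerical and adiabatic studies away from extremality \cite{BC}.

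Here we prove that the solitons of \cite{FKS} are also stable attractors in time, for an arbitrary prepotential. Only an excess of energy is required to be small. Section 2 collects the equations. In section 3 we state the result and derive an identity which bounds the central charge on any light cone. Stability follows in section 4. In section 5 the late-time limit is shown to be static and unique. Section 6 contains examples, one of which shows that the exponents in the exterior estimates are optimal. Our analysis is confined to spherical symmetry and gives no decay rates.

\section{Special Geometry and Spherical Evolution}

Let $\cM$ be the vector multiplet moduli space, or a cover of it on which a symplectic frame is fixed. It is connected and its metric $|d\phi|^2=K_{i\bar j}dz^id\bar z^{\bar j}$ is positive. We do not assume that it is complete. The distance is denoted by $d$. For fixed charges put
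\begin{equation}
W=|Z|=e^{K/2}|q_\Lambda X^\Lambda-p^\Lambda F_\Lambda| \ ,\qquad V=|Z|^2+|DZ|^2=W^2+|\nabla W|^2 \ .
\end{equation}
An attractor point $\phi_*$ is a critical point of $W$ with $r_*=W(\phi_*)>0$. Special geometry gives \cite{FGK}
\begin{equation}\label{hess}
\Hess W=r_*\,{\bf 1}\ ,\qquad \Hess V=4r_*^2\,{\bf 1}\qquad\text{at }\phi_*\ .
\end{equation}

In spherical symmetry the gauge fields are determined by the conserved charges and enter only through $V$. For $ds^2=-\Omega^2du\,dv+r^2d\omega^2$ the field equations are
\begin{align}
\partial_u(r_u/\Omega^2)&=-r|\phi_u|^2/\Omega^2\ ,\label{ray}\\
\nabla_u(r\phi_v)&=-r_v\phi_u-\frac{\Omega^2}{8r^3}\nabla V\ ,\label{wave}\\
\partial_u\partial_v r^2&=-\tfrac12\Omega^2(1-V/r^2)\ ,\label{req}\\
\partial_u\partial_v\ln\Omega^2&=\frac{\Omega^2}{2r^2}+\frac{2r_ur_v}{r^2}-\frac{\Omega^2V}{r^4}-2\langle\phi_u,\phi_v\rangle\ ,\label{om}
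\end{align}
together with (\ref{ray}) and (\ref{wave}) with $u$ and $v$ exchanged. Define the Hawking mass $m$ and the functions $D$, $\kappa$ by
\begin{equation}
D=1-\frac{2m}{r}=-\frac{4r_ur_v}{\Omega^2}\ ,\qquad \kappa=-\frac{\Omega^2}{4r_u}\ ,\qquad\text{so that}\quad r_v=\kappa D\ .
\end{equation}
A prime will denote $d/dr$ along a light cone. On cones of either family
\begin{equation}\label{mass}
m'=\tfrac12r^2D|\phi'|^2+\frac{V}{2r^2}\ ,
\end{equation}
and on ingoing cones $(\ln\kappa)'=r|\phi'|^2$.

Suppose that $\phi_\infty$ is in the basin of $\phi_*$, that is, the downward gradient flow of $W$ carries it to $\phi_*$. The soliton \cite{FKS,FGK} has the metric $-e^{2U}dt^2+e^{-2U}d\vec x^{\,2}$, where, with $\rho=1/|\vec x|$,
\begin{equation}
\frac{dU}{d\rho}=-e^UW\ ,\qquad \frac{d\phi}{d\rho}=-e^U\nabla W\ ,\qquad U(0)=0\ ,\quad\phi(0)=\phi_\infty\ .
\end{equation}
Its mass is $W_\infty=W(\phi_\infty)$. In terms of $r=e^{-U}/\rho$ these equations read
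\begin{equation}\label{sol}
\phi'=X(\phi,r)\equiv\frac{\nabla W}{r(r-W)}\ ,\qquad \sqrt D=1-\frac Wr\ .
\end{equation}
We mark the soliton by a subscript $B$, and set $\phi_B=\phi_*$, $D_B=0$ for $r\le r_*$. Throughout, $x=r-r_*$. For $x>0$,
\begin{equation}\label{solb}
x/C\le r-W_B\le x\ ,\qquad d(\phi_B,\phi_*)+|\nabla W(\phi_B)|\le C\min(x,1)\ .
\end{equation}
To see this, note that $e^{-U}$ is concave in $\rho$, which gives $r-W_B\ge1/\rho$. In the gradient flow time $s=\int e^Ud\rho$, equation (\ref{hess}) shows that $e^{-U}$ grows like $e^{r_*s}$ and that $d(\phi_B,\phi_*)\le Ce^{-r_*s}$. Hence $d(\phi_B,\phi_*)\le C/\rho\le Cx$ and $W_B-r_*=O(x^2)$, from which (\ref{solb}) follows.

\section{Time-Dependent N = 2 Black Holes}

We pose smooth data, satisfying the constraints, on the outgoing cone $C_0=\{u=0,\ v\ge0\}$ and on the ingoing cone $\Cin=\{v=0,\ 0\le u\le u_0\}$. We require $r>0$ and $r_u<0$ on both, and $r_v=1$ on $C_0$. Near the end of $C_0$, $\phi$ is to be a smooth function of $1/r$ with limit $\phi_\infty$. Then $m$ tends to a finite Bondi mass $M_0$ along $C_0$, and (\ref{ray}) gives $r_u<0$ in the whole development.

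An outgoing cone $C_u$ {\it escapes} if it exists for all $v$ and $r\to\infty$ along it. Earlier cones then escape too. The {\it exterior} is the union of the escaping cones, and we say that a black hole forms if $C_{u_0}$ does not escape. By (\ref{ray}), $r_v>0$ and $D>0$ in the exterior, so a trapped or marginally trapped sphere on $\Cin$ guarantees a black hole. By (\ref{mass}), $m$ lies between $\min_{\Cin}m$ and $M_0$, and on every null segment in the exterior
\begin{equation}\label{en}
\int r^2D|\phi'|^2\,dr\le 2\bigl(M_0-\min\nolimits_{\Cin} m\bigr)\ .
\end{equation}
For $r\ge4M_0$ we have $D\ge\frac12$. The Schwarz inequality along ingoing rays then gives
\begin{equation}\label{far0}
d(\phi,\phi_\infty)\le Cr^{-1/2}
\end{equation}
for large $r$, with $C$ depending on the data.

On each escaping cone let
\begin{equation}
g=\exp\Bigl(-\int_r^\infty s|\phi'|^2ds\Bigr)\le1\ .
\end{equation}
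By (\ref{ray}), $dt=\Omega^2du/(2gr_v)$ defines a function of $u$ alone. It is the retarded Bondi time, and
\begin{equation}
ds^2=-g^2D\,dt^2-2g\,dt\,dr+r^2d\omega^2\ .
\end{equation}
The limit of $m$ along the cone is the Bondi mass $M(t)$. Note that $\inf g_B>0$, by (\ref{sol}) and (\ref{solb}).

The local departure from supersymmetry is measured by
\begin{equation}\label{Delta}
\Delta=m-W+\frac{W^2}{2r}=\frac{(r-W)^2-r^2D}{2r}\ ,\qquad \eta=(r-W)\phi'-\frac{\nabla W}{r}\ .
\end{equation}
Both vanish on the soliton. We call the data {\it $\ep$-close} to BPS if
\begin{equation}\label{close}
M_0\le W_\infty+\ep\ ,\qquad\text{and}\qquad \frac{(W-r)_+^2}{r}-\Delta\le\ep\quad\text{wherever $\Delta<0$ on $\Cin$}\ .
\end{equation}
This holds for small perturbations of the soliton, with $\Cin$ reaching slightly beyond its horizon. We will see that the second condition is empty if $\Cin$ ends on a trapped or marginally trapped sphere. No other norm of the data needs to be small.

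By a static black hole we mean a static, asymptotically flat solution which is smooth with $D>0$ for $r>r_h>0$, has its moduli in a compact set, and has $D\to0$ at $r_h$.

\medskip\noindent{\bf Theorem.} {\it Let $\phi_\infty$ lie in the basin of $\phi_*$. There are positive constants $\ep_0,k,C$, depending only on the prepotential, the charges and $\phi_\infty$, such that {\rm (A)} and {\rm (B)} hold for all $\ep$-close data with $0<\ep\le\ep_0$.

\smallskip\noindent{\rm (A)} The solution is smooth in the exterior and on the event horizon, if there is one. It obeys there
\begin{equation}\label{A}
d(\phi,\phi_B(r))\le C\sqrt{\frac{\ep}{\max(x,\sqrt\ep)}}\ ,\qquad |\sqrt D-\sqrt{D_B}|\le C\sqrt\ep\ ,\qquad x\ge-C\sqrt\ep\ ,
\end{equation}
and $|\ln(g/g_B)|\le C\sqrt{\ep r}/x$ for $x\ge k\sqrt\ep$. If a black hole forms, then $t$ ranges over $[0,\infty)$, and the radius of the event horizon is nondecreasing with limit $r_+\le r_*+k\sqrt\ep$.

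\smallskip\noindent{\rm (B)} If a black hole forms, $M(t)$ decreases to a limit $M_f\ge W_\infty$. There is one static black hole, of mass $M_f$ and with $r_+\le r_h\le r_*+k\sqrt\ep$, to which $\phi$, $m$ and $g$ converge as $t\to\infty$, uniformly on $r\ge r_1$ for every $r_1>r_h$. If $M_f>W_\infty$, its horizon is smooth and non-degenerate. If $M_f=W_\infty$, it is the soliton, and $r\to r_*$, $\phi\to\phi_*$ along the event horizon.

\smallskip\noindent{\rm (C)} Suppose that $W>0$ on $\cM$ and that the sets $\{W\le{\rm const}\}$ are compact. Take any data, of any size, which form a black hole. The solution is smooth up to the event horizon and $t$ ranges over $[0,\infty)$. Every sequence $t_n\to\infty$ has a subsequence along which the solution converges, in the sense of {\rm (B)}, to a static black hole of mass $M_f\ge W_\infty$. The last sentence of {\rm (B)} remains true.}
\medskip

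The starting point is the following identity, which results from inserting (\ref{mass}) and $V=W^2+|\nabla W|^2$ into (\ref{Delta}):
\begin{equation}\label{bog}
\Delta'+r|\phi'|^2\Delta=\tfrac12|\eta|^2\ .
\end{equation}
It holds on ingoing and outgoing cones, for either sign of $D$. It is a time-dependent form of the static sum of squares in \cite{FGK}. For constant $W$, $\Delta$ is the extremality defect used by Kehle and Melo de Oliveira \cite{KM} in their spherical version of Reall's third law \cite{Re}. At zeros of $Z$ we put $\nabla W=0$. Then (\ref{bog}) holds almost everywhere with $\ge$ in place of $=$, which suffices for the rest of this section.

By (\ref{bog}), once $\Delta\ge0$ this persists outwards. Since $\Delta\ge0$ wherever $D\le0$, our claim about the second condition in (\ref{close}) follows.

Now consider an escaping cone. At any point with $W\ge r$ we must have $\Delta<0$. Indeed $r>W$ far out, by (\ref{far0}), so there is a last zero of $r-W$, and there $\Delta=-rD/2<0$. The set $\{\Delta<0\}$ is an initial segment of the cone, on which $\Delta'\ge\frac12|\eta|^2\ge0$. Where also $W>r$, the inequality $|a+b|^2\ge4\langle a,b\rangle$ gives
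\begin{equation}
\Delta'\ge\frac{2(W-r)W'}{r}\ge\Bigl(\frac{(W-r)^2}{r}\Bigr)'\ .
\end{equation}
So $(W-r)_+^2/r-\Delta$ does not increase on this segment. We conclude that for $\ep$-close data, with $\ep$ of any size,
\begin{equation}\label{bound}
\Delta\ge-\ep\ ,\qquad W\le r+\sqrt{\ep r}\ ,\qquad W\le r(1+\sqrt D)
\end{equation}
throughout the exterior. If $\Delta\ge0$ on $\Cin$ we obtain the sharper bound
\begin{equation}\label{BY}
|Z(\phi)|\le r\Bigl(1-\sqrt{1-2m/r}\,\Bigr)\ ,
\end{equation}
which the soliton saturates. Thus a sphere whose radius is close to $r_*$ leaves the moduli almost no room to move, however rapid the evolution.

\section{Stability from the Central Charge}

We first prove the estimates in (A) on an escaping cone. Let $b(r)=d(\phi,\phi_B(r))$, which tends to zero at infinity. We move inwards through the region $x\ge k\sqrt\ep$ for as long as
\begin{equation}\label{boot}
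b\le b_0\ ,\qquad |W-W_B|\le\tfrac12(r-W_B)\ ,\qquad g\ge\tfrac12\inf g_B\ ,
\end{equation}
where $b_0$ is a small constant. Since $g'=r|\phi'|^2g$, the identity (\ref{bog}) integrates to
\begin{equation}\label{int}
M(t)-W_\infty=g\Delta(r)+\tfrac12\int_r^\infty g|\eta|^2ds\ .
\end{equation}
With (\ref{bound}) this gives $|\Delta|\le C\ep$ and $\int_r^\infty|\eta|^2ds\le C\ep$.

The moduli obey $\phi'=X+\eta/(r-W)$, and
\begin{equation}\label{S}
S\equiv\nabla X=\frac{\Hess W}{r(r-W)}+\frac{\nabla W\otimes\nabla W}{r(r-W)^2}\ .
\end{equation}
Fix a small $x_1>0$, and then take $b_0$ sufficiently small. For $x\le x_1$ the points $\phi$ and $\phi_B$ lie in a convex ball about $\phi_*$ on which $W$ is convex, by (\ref{hess}). Along the geodesic joining them we then have $W<r$ and $S\ge0$. For $x\ge x_1$ we have $S\ge-C/r^2$ along this geodesic. The first variation of length gives, in both cases,
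\begin{equation}
-b'\le\frac{Cb}{r^2}+\frac{C|\eta|}{x}\ .
\end{equation}
The inequalities of Gronwall and Schwarz, and then (\ref{solb}), yield
\begin{equation}\label{b}
b\le C\sqrt{\ep/x}\ ,\qquad |W-W_B|\le C\bigl(\min(x,1)\,b+b^2\bigr)\ ,\qquad \bigl||\phi'|-|\phi_B'|\bigr|\le\frac Cx\Bigl(|\eta|+\frac br\Bigr)\ .
\end{equation}
By the triangle inequality in $L^2(r\,dr)$, the last of these implies
\begin{equation}
\bigl|\sqrt{-\ln g}-\sqrt{-\ln g_B}\,\bigr|\le C\sqrt{\ep r}/x\ .
\end{equation}
The constants do not depend on $k$. If $k$ is large and $\ep_0$ is then taken small, all three conditions (\ref{boot}) are strictly improved. They therefore hold on the whole part $x\ge k\sqrt\ep$ of the cone. From $r^2D=(r-W)^2-2r\Delta$ we also get, there,
\begin{equation}\label{Dlow}
|\sqrt D-\sqrt{D_B}|\le C\sqrt\ep\ ,\qquad D\ge x^2/(Cr^2)\ .
\end{equation}

At $x=k\sqrt\ep$ the moduli are within $C\ep^{1/4}$ of $\phi_*$. Further in, (\ref{bound}) gives $W\le r_*+C\sqrt\ep$. By continuity and (\ref{hess}), the moduli stay within $C\ep^{1/4}$ of $\phi_*$. In particular $W\ge r_*$, so (\ref{bound}) gives $x\ge-C\sqrt\ep$ and $D\le C\ep$. This proves the estimates in (A) in the exterior.

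It follows that
\begin{equation}\label{cpt}
\text{in the exterior, $\phi$ takes values in a compact subset of $\cM$.}
\end{equation}
Under the hypothesis of (C) the same is true for all data, by (\ref{far0}) at large $r$ and by (\ref{bound}) at bounded $r$. In the rest of this section and in section 5.1 we use only (\ref{cpt}), and constants may depend on the data.

The global structure is now found along the lines of \cite{Daf}. Consider a bounded rectangle in $(u,v)$ in which $r_v>0$, $m$ is bounded, $r$ is bounded away from zero and $\phi$ stays in a compact set. Since $\kappa_u\le0$, both $\kappa$ and $r_v$ are bounded. From (\ref{req}),
\begin{equation}
\partial_v\ln|r_u|=\frac\kappa r\Bigl(\frac{2m}r-\frac V{r^2}\Bigr)\ ,
\end{equation}
so $\ln|r_u|$ and $\Omega^2$ are bounded. The two equations (\ref{wave}) then give linear Gronwall inequalities for $|r\phi_u|$ and $|r\phi_v|$, which bound both. This bounds $\ln\kappa$ and $\ln\Omega^2$, and (\ref{om}) bounds the first derivatives of $\ln\Omega^2$. We have $C^1$ bounds for a semilinear wave system in two dimensions, so the solution extends smoothly to the closed rectangle. In particular it is smooth on $[0,u_H]\times[0,\infty)$, where $u_H$ is the supremum of the escaping values of $u$.

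We will use the following consequence of (\ref{en}). If $D\ge c_0>0$ along an ingoing segment, then $\ln\kappa$ changes by at most $C/c_0$ along it. If the segment starts on $C_0$, then $r_v=\kappa D$ has a positive lower bound at its end, independent of $v$.

Suppose that $C_{u_H}$ escapes and $u_H<u_0$. Slightly later cones then reach a very large radius with $r_v>0$. Beyond it $D\ge\frac12$ and (\ref{far0}) continue to hold. These cones therefore exist for all $v$ and escape, a contradiction. So either all cones escape, or $C_{u_H}$ is an event horizon along which $r$ tends to a finite limit $r_+$. The lower bound on $r_v$ shows that $r_+\le2M_0$. With (\ref{Dlow}) it shows that $r_+\le r_*+k\sqrt\ep$ in case (A). Ingoing rays obey $dr/dt=-gD/2\ge-C$, and they pass from arbitrarily large radius on $C_0$ to $r\le r_+$. Hence $t$ is unbounded. This completes the proof of (A).

We also need the fact that $D\to0$ along the event horizon. The limit exists because $m$ and $r$ are monotone. Suppose that $D\ge4c_0>0$ on the horizon for $v\ge v_1$, and let a subscript $H$ denote horizon values. Since $r_v=\kappa D$ and $m_v\ge r^2|\phi_v|^2/2\kappa$, the integral
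\begin{equation}
\sigma=\int_{v_1}^\infty\Bigl(\kappa+\frac{r^2|\phi_v|^2}{\kappa}\Bigr)_Hdv
\end{equation}
is finite, and it is small for large $v_1$. Choose $u_1<u_H$ such that $D\ge3c_0$ on $[u_1,u_H]\times\{v_1\}$. As long as $D\ge c_0$ in the strip to the future of this segment, we have $\kappa_H\le\kappa\le C\kappa_H$. Integrating (\ref{wave}) in $u$ and using (\ref{en}) gives $|r\phi_v|\le|r\phi_v|_H+C\kappa_H$. Hence $r$ and $m$ change by at most $C\sigma$ along the outgoing cones of the strip. For small $\sigma$ the bound on $D$ persists and $C_{u_1}$ fails to escape, a contradiction. The last inequality in (\ref{bound}) now gives
\begin{equation}\label{hor}
\limsup_{v\to\infty}W(\phi_H)\le r_+\ .
\end{equation}

\section{Static Geometry from Late-Time Evolution}

From now on we assume that a black hole forms. The plan is to show that a solution which has stopped radiating is static near infinity, and to propagate this inwards. Rigidity arguments of this kind appear in \cite{DKM}. Our variables are adapted from Christodoulou's treatment of the free scalar \cite{Chr}.

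\subsection{Existence of static limits}

Choose a proper smooth embedding $\iota$ of $\cM$ in a Euclidean space, with $\iota(\phi_\infty)=0$, whose covariant Hessian ${\cal B}$ vanishes at $\phi_\infty$. This is arranged by subtracting the quadratic Taylor term in normal coordinates, cut off to a small ball. Extend ${\cal B}$, the metric, $V$ and $P=\frac14d\iota(\nabla V)$ smoothly off the image. Let $L=\partial_t-\frac12gD\,\partial_r$ be the ingoing null vector, let primes refer to outgoing cones, and put
\begin{equation}
y=\iota(\phi)\ ,\qquad Y=ry\ ,\qquad h=Y'\ ,\qquad j=rLy\ .
\end{equation}
Then $y'=(rh-Y)/r^2$, and (\ref{ray})--(\ref{req}) give
\begin{align}
Lh&=\tfrac12g\Bigl(\frac{2m}r-\frac V{r^2}\Bigr)y'+{\cal B}(j,y')-\frac{gP}{r^3}\ ,\label{h}\\
j'&=\tfrac12gDy'+{\cal B}(j,y')-\frac{gP}{r^3}\ ,\label{j}\\
\partial_tm&=-|j|^2/g+\tfrac14r^2gD^2|y'|^2\ .\label{mt}
\end{align}

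The covariant form of (\ref{j}) is $\nabla_r(rL\phi)=\frac12gD\phi'-g\nabla V/4r^3$. Its right side has bounded integral by (\ref{en}), and $L\phi=-\frac12gD\phi_u/r_u$ is bounded on $\Cin$. So $j$ is bounded in the whole exterior.

Fix $R>4M_0$, larger than $r$ on $\Cin$. For $r\ge R$, $gD$ is bounded below and
\begin{equation}
|Lh|\le\frac Cr\Bigl(\frac1r+|y|\Bigr)(|h|+|y|)+\frac C{r^3}\ .
\end{equation}
We integrate along ingoing rays from $C_0$, where $h=O(r^{-2})$. The bound (\ref{far0}) and Gronwall's inequality give $h=O(1/r)$, hence $y=O(\ln r/r)$. Repeating gives $h=O(\ln^2r/r^2)$ and $y=O(1/r)$. A third step gives, uniformly in $t$,
\begin{equation}\label{far}
|Y|+r^2|h|+|j|\le C\ .
\end{equation}
Thus $Y$ tends to a bounded scalar charge $\Sigma(t)$ as $r\to\infty$. By (\ref{j}), $j$ converges uniformly as well. From $\partial_tY=j+\frac12gD(h-y)$ and (\ref{mt}) we find
\begin{equation}
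\lim_{r\to\infty}j=\dot\Sigma\ ,\qquad \dot M=-|\dot\Sigma|^2\ .
\end{equation}
So $M$ decreases to a limit $M_f$, and $\dot\Sigma$ is square integrable.

Given $t_n\to\infty$, pass to a subsequence with $\Sigma(t_n)\to\bar\Sigma$. On each {\it window} $|t-t_n|\le T$ we have $\int|\dot\Sigma|dt\to0$, so $\Sigma\to\bar\Sigma$ and $M\to M_f$ uniformly. The static equations are (\ref{mass}), $g'=r|\phi'|^2g$ and
\begin{equation}\label{stat}
\nabla_r(A\phi')=\frac{g\nabla V}{2r^2}\ ,\qquad A=r^2gD\ .
\end{equation}
In the variable $1/r$ they are regular at $1/r=0$. Let a bar denote the static solution with asymptotic data $(\phi_\infty,\bar\Sigma,M_f)$. Let $(r_h,\infty)$ be the maximal interval on which it is smooth with $\bar D>0$.

Call $r_1>\max(r_+,r_h)$ {\it admissible} if there is a $c_0>0$ such that, for every $T$ and all large $n$, $D\ge c_0$ on the part $r\ge r_1$ of the window. Large radii are admissible. On such a region $g$ is bounded below by (\ref{en}). Integrating (\ref{h}) inwards from $R$ extends (\ref{far}) to it, with a constant independent of $T$.

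Let $\delta$ denote the difference between the evolving and the static solution, and put
\begin{equation}
E=|\delta Y|+r|\delta h|+|\delta m|+|\delta g|\ .
\end{equation}
Subtract the two sets of equations. Using (\ref{far}), ${\cal B}=O(1/r)$ and $\bar h'=O(r^{-3})$, we obtain for $r\ge r_1$
\begin{equation}\label{diff}
|\delta m'|+|\delta g'|\le\frac{CE}{r^2}\ ,\qquad |\delta j'|\le\frac{C(E+|\delta j|)}{r^2}\ ,\qquad |L\,\delta h|\le\frac{C(E+|\delta j|)}{r^3}\ .
\end{equation}
The second inequality gives $|\delta j|\le C|\dot\Sigma|+C\int_r^\infty Es^{-2}ds$. For any function $f(t,r)$ write
\begin{equation}
[f](r)=\sup_T\ \limsup_{n\to\infty}\ \max_{|t-t_n|\le T}|f(t,r)|\ ,\qquad\text{and let}\quad I(r)=\int_r^\infty[E]\,\frac{ds}{s^2}\ .
\end{equation}
Integrate the third inequality along an ingoing ray, back to a fixed radius $s_0$ where $|\delta h|\le C/s_0^2$. This takes a bounded time, so the ray stays in a larger window and the contribution of $\dot\Sigma$ tends to zero. Fatou's lemma and the limit $s_0\to\infty$ give
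\begin{equation}
[\delta h](r)\le C\int_r^\infty([E]+I)\,\frac{ds}{s^3}\ .
\end{equation}
It follows that $r[\delta h]$ and $[\delta Y]\le\int_r^\infty[\delta h]ds$ are at most $CI$. The first inequality in (\ref{diff}) gives the same for $[\delta m]$ and $[\delta g]$. Thus $[E]\le CI$. Since $[E]$ is bounded, Gronwall's inequality forces $[E]=0$. The radial derivatives of $\phi$, $m$ and $g$ are $O(r^{-2})$, so these fields converge uniformly on $r\ge r_1$.

Because $m$ increases outwards, $D(t,r)\ge1-2m(t,r_1)/r$ for $r\le r_1$. If the infimum of the admissible radii exceeded $\max(r_+,r_h)$, then $\bar D$ would be positive there, and this inequality would make slightly smaller radii admissible. So convergence holds for all $r>\max(r_+,r_h)$.

Suppose that $r_h<r_+$. The same inequality bounds $D$, and hence $g$, from below on the exterior part of the windows with $r\ge r_+-\beta$, for some $\beta>0$. The ingoing ray through $(t_n,R)$ has $v\to\infty$ as $n\to\infty$, so it remains above $r_+-\beta$ for all $t$. Yet it falls at a definite rate throughout arbitrarily long windows, which is impossible.

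Therefore $r_h\ge r_+$, and $\bar\phi$ inherits (\ref{cpt}). If $\bar D$ had a positive limit at $r_h$, then $\bar g$ would be bounded below, (\ref{stat}) would bound $\bar\phi'$, and the solution would continue. So $\bar D\to0$, and the limit is a static black hole.

\subsection{The final state}

We drop the bars. Since $D\to0$ at $r_h$, the lower limit of $\Delta$ there is nonnegative. So (\ref{int}) gives $M_f\ge W_\infty$. Equality forces $\eta=\Delta=0$, which is the soliton (\ref{sol}). In that case all limits coincide, and $r_+\le r_h=r_*$. Then (\ref{hor}) gives $r_+=r_*$ and $\phi_H\to\phi_*$.

In this last step we used that $W>r_*$ on the range of $\phi_H$ except at $\phi_*$. In case (B) this follows from (A). In case (C) every gradient line ends at a critical point, which is a non-degenerate minimum by (\ref{hess}). The basins are open and partition $\cM$, so there is only one, and $\phi_*$ is the global minimum. This proves (C).

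To describe the horizon we use the form of the static equations given in \cite{FGK}. Put $e^{2U}=g^2D$, $d\rho=-dr/A$ and $\chi=(U,\phi)\in{\mathbb R}\times\cM$. Then
\begin{equation}\label{fgk}
\nabla_\rho\chi_\rho=\tfrac12\nabla(e^{2U}V)\ ,\qquad |\chi_\rho|^2-e^{2U}V=c^2\ ,\qquad re^U=\frac{c}{\sinh c\rho}\ ,
\end{equation}
where $c^2=M_f^2+|\Sigma|^2-V(\phi_\infty)$. Since $re^U\to0$ at $r_h$, we can take $c$ real and nonnegative, and the horizon is at $\rho=\infty$.

If $c>0$, then $e^{2U}$ is comparable to $w=e^{-2c\rho}$. Equation (\ref{fgk}) gives $U_\rho\to-c$, then $\phi_\rho\to0$, and then $|U_\rho+c|+|\phi_\rho|\le Cw$. With $f=-\ln[r(1-w)]$ the equations become
\begin{equation}
(wf_w)_w=e^{2f}V\ ,\qquad \nabla_w(w\phi_w)=\tfrac12e^{2f}\nabla V\ .
\end{equation}
These are radial Poisson equations in a plane. By the usual contraction argument, solutions with bounded derivatives at $w=0$ are determined by their values there, and are smooth in $w$ and in those values. Also $r_w=2c/[g(1-w)^2]>0$ and $D=w(1-w)^2r_w^2/r^2$. So the horizon is smooth and non-degenerate, and the solution depends smoothly on the {\it horizon data} $(r_h,\phi(r_h))$.

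If $c=0$, put ${\cal W}=e^UW$ and $\pi=\chi_\rho+\nabla{\cal W}$. Since $e^{2U}V=|\nabla{\cal W}|^2$, we have $\nabla_\rho\pi=(\Hess{\cal W})\pi$ and $|\pi|\le2|\nabla{\cal W}|\to0$. In case (B) the moduli are close to $\phi_*$ for large $\rho$, where $\Hess{\cal W}>0$. So $|\pi|$ is eventually nondecreasing, and must vanish identically. This is again the soliton. Hence in case (B), $M_f>W_\infty$ implies $c>0$.

\subsection{Uniqueness of the limit}

It remains to show that in case (B), with $M_f>W_\infty$, the limit is independent of the sequence. The limit points of $\Sigma(t)$ form a connected set. If there is more than one, some of them accumulate at another. The corresponding horizon data also converge, because the decay in $\rho$ found above is uniform. All these solutions have the same mass and the same $\phi_\infty$. Hence the differential of the smooth map from horizon data to $(M,\phi_\infty)$ has a kernel. We show that this is impossible for small $\ep_0$.

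Let $\xi$ and $\mu$ be the variations of $\phi$ and $m$ at fixed $r$ along a nonzero vector of the kernel. They are smooth at $r_h$ and vanish at infinity. Linearizing (\ref{mass}) and using (\ref{stat}) shows that $g\mu-A\langle\phi',\xi\rangle$ is constant, so
\begin{equation}\label{mu}
\mu=r^2D\langle\phi',\xi\rangle\ .
\end{equation}
In particular $r_h$ does not vary, and so $\xi(r_h)\ne0$. We have
\begin{equation}\label{Ap}
(A/r)'=g(1-V/r^2)\ ,
\end{equation}
which turns (\ref{stat}) into $r^2D\nabla_r\phi'+r(D+1-V/r^2)\phi'=\nabla V/2r^2$. Linearizing this and inserting (\ref{mu}) gives
\begin{gather}
\nabla_r(A\nabla_r\xi)=g\,{\cal U}\xi\ ,\label{jac}\\
{\cal U}=\frac{\Hess V}{2r^2}+\frac{\nabla V\otimes\phi'+\phi'\otimes\nabla V}{r}-2(r^2-V)\,\phi'\otimes\phi'-r^2D\,{\rm Riem}(\,\cdot\,,\phi')\phi'\ .\nonumber
\end{gather}

We claim that ${\cal U}>0$ in a throat $x\le x_2$ of fixed size. Take units with $r_*=1$. Let $o(1)$ denote quantities which are small when $x_2$ is small and $\ep_0\le x_2^3$. Put $a=d(\phi,\phi_*)$, which is small in the throat by (A). The bound (\ref{BY}) applies to the static solution, so $a^2\le Cx$ and $D\le Cx^2$. If $a(r_h)=0$, then $\phi\equiv\phi_*$ and the claim is clear. Otherwise (\ref{stat}), (\ref{hess}) and the convexity of $a$ give
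\begin{equation}
(Aa')'\ge(2-o(1))\,ga\ ,
\end{equation}
so $a$ is increasing. Since $V\ge1$, (\ref{Ap}) gives $A'\le(2+o(1))gx$. It follows that $A(xa'-\frac34a)$, which vanishes at $r_h$, is increasing. Thus $a/x^{3/4}$ increases. As $a\le Cx_2$ at $x_2$ by (A), we get $a^2=o(1)\,x$, and therefore $1-V/r^2\ge x/C$. Integrating (\ref{stat}) and (\ref{Ap}) from $r_h$, and using that $a$ and $g$ increase, we find
\begin{equation}
|\phi'|\le C\,\frac{\int ga\,dr}{\int gx\,dr}\le\frac{Ca}{x}\ .
\end{equation}
Every term of ${\cal U}$ after the first is now $O(a^2/x)=o(1)$, and the first is $2+o(1)$. This proves the claim. Equation (\ref{jac}) and $A(r_h)=0$ then imply $\langle\xi,\nabla_r\xi\rangle\ge0$ in the throat.

Suppose that such $\xi$ exist for a sequence $\ep\to0$. By (A) and (\ref{stat}) the backgrounds converge to the soliton, in $C^2$ as functions of $1/r$, on every region $r\ge r_1>r_*$. Equation (\ref{jac}) is regular in $1/r$ at infinity, and we normalize $\xi$ by $\lim r|\xi|=1$. In the limit we obtain a nonzero solution of (\ref{jac}) on the soliton. It vanishes at infinity, and $|\xi|$ is nondecreasing in the throat.

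On the soliton the variations of $\phi_\infty$ obey $\nabla_r\xi=S\xi$, with $S$ the symmetric matrix (\ref{S}). They span each tangent space. They satisfy (\ref{mu}) because $\Delta\equiv0$, and so they solve (\ref{jac}). This yields the Riccati equation $\nabla_r(AS)+AS^2=g\,{\cal U}$. For our limiting $\xi$, the vector $\zeta=A(\nabla_r\xi-S\xi)$ therefore obeys
\begin{equation}
\nabla_r\zeta=-S\zeta\ ,\qquad \langle\zeta,\xi\rangle'=|\zeta|^2/A\ .
\end{equation}
At infinity $\langle\zeta,\xi\rangle\to0$. Near the horizon $A=O(x^2)$, $S=O(1/x)$ and $\xi$ is bounded, so $\langle\zeta,\xi\rangle\ge-Cx$. Hence $\zeta=0$. But a solution of $\nabla_r\xi=S\xi$ which vanishes at infinity is zero, since $S=O(r^{-2})$. This contradiction completes the proof of the theorem.

\medskip
The theorem contains a form of the third law that holds even in infinite time (compare \cite{Re,KM}). In cases (B) and (C), {\it if $\Cin$ contains a strictly trapped sphere then $M_f>W_\infty$}. Indeed (\ref{bog}) then gives $\Delta>0$ on the event horizon at $v=0$. If $M_f=W_\infty$, we would have $r_*\le W\le r\le r_+=r_*$ on the whole horizon by (\ref{BY}), and so $D=\Delta=0$ there.

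\section{Examples}

\subsection{$SU(1,n)$ black holes}

The prepotential is $F=(X^0)^2-(X^i)^2$, with $e^{-K}=1-|z|^2$. The case $n=1$ is the axion-dilaton system. For any charge with an attractor point, a duality rotation moves that point to $z=0$, and then
\begin{equation}
W=\frac{r_*}{\sqrt{1-|z|^2}}=r_*\cosh d(\phi,\phi_*)\ .
\end{equation}
Part (C) applies. For data of any size with a trapped sphere on $\Cin$, (\ref{BY}) shows that everywhere on the event horizon
\begin{equation}
\cosh^2d(\phi_H,\phi_*)\le\frac{\pi r_+^2}{\pi r_*^2}\ .
\end{equation}
The excursion of the moduli is thus limited by the ratio of the final entropy to the BPS entropy.

\subsection{Calabi-Yau black holes}

Parts (A) and (B) use only a neighborhood of one attractor flow line. They apply to the cubic prepotentials considered in \cite{FKS}, and to their instanton corrected versions, whenever the flow is regular. Conifold points and other basins elsewhere in moduli space play no role.

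For the $STU$ model, use polydisc coordinates centred at the attractor point. After a phase rotation,
\begin{equation}
W=r_*\,\frac{|1+z_1z_2z_3|}{\prod_i(1-|z_i|^2)^{1/2}}\ \ge\ \frac{r_*}{\sqrt{8\min_i(1-|z_i|)}}\ .
\end{equation}
So (C) applies as well.

\subsection{Perturbations of the Reissner-Nordstr\"om solution}

Take $\phi_\infty=\phi_*$ and $r_*=1$. The solution with constant moduli and mass $1+\ep$ has $r_+-1=\sqrt{2\ep}+O(\ep)$. The exponent $\frac12$ in (A) is therefore optimal.

For the exponent $\frac14$, let $\Cin$ carry the extremal solution from $x=\ell$ down to $x=0$. On $C_0$ let $\phi=\phi_*$ except for $\ell<x<2\ell$. There it runs along a geodesic to the distance $\theta\sqrt\ell$ and back, with $|\phi'|\le C\theta/\sqrt\ell$. By (\ref{mass}), the function $\tilde m=m+1/2r-1$ obeys
\begin{equation}
\tilde m'=\tfrac12r^2D|\phi'|^2+\frac{V-1}{2r^2}\ ,\qquad r^2D=x^2-2r\tilde m\ .
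\end{equation}
Hence $0\le\tilde m\le C\theta^2\ell^2$, and $D>0$ on $C_0$ for a small fixed $\theta$. These data form a black hole and are $\ep$-close with $\ep=C\theta^2\ell^2$. The moduli move a distance of order $\ep^{1/4}$ from $\phi_*$, so the first estimate in (\ref{A}) cannot be improved.

\vskip .5cm

To summarize, the central charge which drives the radial flow of an N = 2 black hole also controls its spherical evolution in time. Several questions remain. When $M_f>W_\infty$ we have proved $r_+\le r_h$ but not equality. We have not shown that the data with $M_f=W_\infty$ form a hypersurface, as they do in the uncoupled model \cite{AKU}. Perturbations without spherical symmetry will require a substitute for the identity (\ref{bog}).

\end{document}
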